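\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Coro}{Corollary}[section]
\newtheorem{Question}{Question}[section]
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{On the Structure of Almost Transitive Subspaces of $L_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the structure that almost transitivity forces on a closed subspace of $L_p$, $1\le p<\infty$. Such a subspace is either isometric to a Hilbert space, or there is a unique $r\neq2$ such that it embeds isometrically in $L_r$ and contains almost isometric, almost contractively complemented copies of $L_r$. In particular, an almost transitive complemented subspace of $L_p$ is a Hilbert space or is isomorphic to $L_p$, and Mazur's rotation problem has a positive answer for the subspaces of $L_p$ that contain no $L_r$ with $r\ne2$. Only a local form of transitivity is used, and for this form we obtain a complete isomorphic classification. We also construct almost transitive subspaces of $L_p$ that contain $L_p$ almost isometrically, although each of their non--zero elements is non--zero almost everywhere.
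\end{abstract}

\section{Introduction}

Mazur's rotation problem \cite{banach} asks whether a separable Banach space whose isometry group is transitive on the unit sphere must be a Hilbert space. Much of the work on it concerns \emph{almost transitive} spaces, in which the orbits are only required to be dense in the sphere (see the surveys \cite{becerra,cfr}). The basic examples are the spaces $L_p=L_p[0,1]$, $1\le p<\infty$ \cite{rolewicz}. Greim, Jamison and Kami\'nska \cite{gjk} studied other function spaces, and Lusky \cite{lusky} showed that every separable space is $1$--complemented in a separable almost transitive one. Restrictions on such spaces have been harder to find. Ferenczi and Rosendal \cite{fr} gave the first superreflexive space with no almost transitive renorming. Dilworth and Randrianantoanina \cite{dr} proved that no infinite--dimensional subspace of $\ell_p$, $p\ne2$, has one. They deduced that an infinite--dimensional subspace of $L_p$, $p>2$, with such a renorming contains $\ell_2$. This leaves a wide gap between the necessary condition and the basic example. The space $\ell_p(\ell_2)$ and the complemented subspaces of $L_p$ built by Bourgain, Rosenthal and Schechtman \cite{brs} lie in this gap.

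Our goal is to close the gap for the norm inherited from $L_p$. We show that an almost transitive subspace $X$ of $L_p$ which is not a Hilbert space satisfies
\[
 L_r\hookrightarrow X\hookrightarrow L_r\qquad\mbox{for some } r\ne2,
\]
where the second embedding is isometric, and the first is almost isometric with almost contractively complemented range. Here $r=p$ if $p>2$, and $p\le r<2$ if $p<2$.

In Section~\ref{sec:weights}, we separate the subspaces of $L_p$ into \emph{positive} and \emph{null} ones. A variational problem with a unique solution allows us to change the exponent isometrically, until $X$ is either null or a Hilbert space. In Section~\ref{sec:divisible}, we show that in the null case every vector can be cut into two almost disjoint halves, and that this property alone produces complemented copies of $L_r$.

Section~\ref{sec:class} contains the classification results. They hold under a weak hypothesis, which we call \emph{local transitivity}, and under this hypothesis our necessary condition is also sufficient, up to isomorphism. We find all almost transitive complemented subspaces of $L_p$ up to isomorphism. We also treat equivalent norms for which an amenable group acts almost transitively.

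In Section~\ref{sec:examples}, we construct almost transitive subspaces of $L_p$ in which no non--zero function vanishes on a set of positive measure. They show that the copies of $L_r$ cannot be taken isometric. They also mark the limit of our results. We answer Mazur's question for the subspaces of $L_p$ that contain no $L_r$, $r\neq 2$, but \emph{not} for all subspaces of $L_p$. The section ends with the questions that remain.

Some recent work is related to ours. Wu \cite{wu} characterizes Hilbert spaces among the asymptotically transitive spaces of Talponen \cite{talponen} through their finite--codimensional subspaces. He also shows that an asymptotically Hilbertian space with an almost transitive norm is isomorphic to a Hilbert space. Related work of Xiang on stable almost transitive spaces is known to us only through the account in \cite{wu}. The renorming theorems of \cite{dr,wu} apply to arbitrary equivalent norms. Our conclusions for subspaces of $L_p$ are much stronger, but they require either the $L_p$--norm or amenability.

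\section{Preliminaries}\label{sec:prelim}

The scalars are real or complex, all exponents lie in $[1,\infty)$, and subspaces are closed and non--zero. By a Hilbert space we mean a space whose given norm comes from an inner product. A linear map $U$ is an \emph{$\eps$--isometry} if $(1+\eps)^{-1}\|e\|\le\|Ue\|\le(1+\eps)\|e\|$ for all $e$ in its domain.

\begin{Def}
A Banach space $X$ is \emph{transitive} (\emph{almost transitive}) if the orbit of each unit vector under the surjective linear isometries of $X$ is equal to (dense in) the unit sphere. It is \emph{locally transitive} if for all unit vectors $x,y$, all finite--dimensional subspaces $E\ni x$ and all $\eps>0$, there is an $\eps$--isometry $U:E\to X$ with $Ux=y$.
\end{Def}

In the last definition it is enough to ask for $\|Ux-y\|\le\eps$. Indeed, if $\varphi$ is a norm--one functional with $\varphi(x)=1$, then $U+\varphi(\cdot)(y-Ux)$ is within $\eps$ of $U$ and maps $x$ to $y$. Hence almost transitive spaces are locally transitive. So are the asymptotically transitive spaces of \cite{talponen}, for which $U$ is required to be an automorphism of $X$.

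For $u,v\in L_p$, set
\[
 \omega(u,v):=\int\min(|u|,|v|)^p,\qquad
 \Delta(u,v):=\|u+v\|^p+\|u-v\|^p-2\|u\|^p-2\|v\|^p .
\]

\begin{Def}
A subspace $X\subset L_p$ is \emph{null} if the infimum of $\omega(u,v)$ over the unit vectors $u,v\in X$ is zero. Otherwise it is \emph{positive}.
\end{Def}

\begin{Rem}
When $p$ is not an even integer, the isometries of $X$ are induced by non--singular transformations (Hardin \cite{hardin}). Our terms are borrowed from the positive--null decomposition of non--singular actions, which Samorodnitsky \cite{samorodnitsky} applied to stable processes. The weight constructed in Section~\ref{sec:weights} plays the part of a finite invariant measure. We do not use the action itself, so even exponents need no separate treatment.
\end{Rem}

The next two lemmas are elementary, and are proved in the Appendix.

\begin{Lem}\label{lem:compare}
Let $F,G,N\ge0$ be continuous functions on a closed cone in a finite--dimensional space, all positively homogeneous of the same positive degree. Suppose that $N$ vanishes only at the origin and that $F=0$ wherever $G=0$. Then for every $\eta>0$ there is $C_\eta<\infty$ with $F\le\eta N+C_\eta G$.
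\end{Lem}

\begin{Lem}\label{lem:overlap}
Let $p\neq2$ and let $(u_n)$, $(v_n)$ be bounded sequences in $L_p$. Then $\omega(u_n,v_n)\to0$ if and only if $\Delta(u_n,v_n)\to0$. In this case $\|u_n+v_n\|^p-\|u_n\|^p-\|v_n\|^p\to0$.
\end{Lem}

Recall that $X$ has \emph{type} $q\in[1,2]$ if, for some $\tau<\infty$ and all finite families $(x_i)$ in $X$,
\[
 \Big(\E\Big\|\sum_i\epsilon_ix_i\Big\|^2\Big)^{1/2}\le\tau\Big(\sum_i\|x_i\|^q\Big)^{1/q},
\]
where the $\epsilon_i$ are independent random signs. Let $p_X$ be the supremum of the types of $X$. We use the following classical results. General references are \cite{ak,rolewicz}.

\begin{itemize}
\item[(F1)] $L_p$ is almost transitive and has type $\min(p,2)$. It contains $L_2$ isometrically, and it contains $L_r$ isometrically if $p\le r\le2$. If $L_r$ and $L_{r'}$ embed isomorphically in each other, then $r=r'$.
\item[(F2)] An infinite--dimensional real Banach space $X$ contains an $\eps$--isometric copy of $\ell_{p_X}^n$ for all $n$ and $\eps>0$ (Maurey and Pisier \cite{mp}).
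\item[(F3)] Let $X$ be separable and let $T_i:X\to L_{s_i}$ be a bounded net of operators, with $s_i\to r$ and $\|T_ix\|\to\|x\|$ for all $x$. Then $X$ embeds isometrically in $L_r$. This holds because an ultraproduct of the $L_{s_i}$ is an abstract $L_r$--space (see \cite{dk}).
\item[(F4)] If $L_r$ is isomorphic to a complemented subspace of $L_p$, then $r\in\{2,p\}$. A complemented subspace of $L_p$ that contains a complemented isomorphic copy of $L_p$ is isomorphic to $L_p$.
\item[(F5)] A subspace of $L_r$ isomorphic to $L_r$ contains a further such subspace which is complemented in $L_r$ (\cite{es} for $r=1$, and \cite[Theorem 9.1]{jmst} for $r>1$).
\end{itemize}

\section{Extremal Weights and the Critical Exponent}\label{sec:weights}

Let $X$ be a subspace of $L_p$, $p\ne2$. Throughout this section, $s=2$ if $p>2$, and $p<s<2$ if $p<2$. Put $\theta:=p/s$ and $\Psi(a):=\int a^\theta$ for measurable $a\ge0$. Let $\mathcal C$ be the convex hull of the functions $|x|^s$, where $x$ ranges over the unit sphere of $X$.

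The following standard observation shows that $\Psi$ is determined on $\mathcal C$ by the norm of $X$.

\begin{Lem}\label{lem:stable}
Let $x_1,\dots,x_n\in L_p$ and let $U$ be an $\eps$--isometry from their span into $L_p$. Then
\[
 (1+\eps)^{-p}\,\Psi\Big(\sum_i|x_i|^s\Big)\le\Psi\Big(\sum_i|Ux_i|^s\Big)\le(1+\eps)^{p}\,\Psi\Big(\sum_i|x_i|^s\Big).
\]
\end{Lem}

\begin{proof}
Let $\xi_i$ be independent scalar random variables with characteristic function $e^{-|z|^s}$. Then $0<\E|\xi_1|^p<\infty$, and $\sum_ic_i\xi_i$ has the law of $(\sum_i|c_i|^s)^{1/s}\xi_1$. By Fubini's theorem,
\[
 \E\Big\|\sum_i\xi_ix_i\Big\|^p=\E|\xi_1|^p\;\Psi\Big(\sum_i|x_i|^s\Big).
\]
Apply this identity to $(x_i)$ and to $(Ux_i)$.
\end{proof}

We now optimize $\Psi$ over $\mathcal C$. Extremal problems of this kind underlie the change of density theorems of Rosenthal \cite{rosenthal} and Maurey \cite{maurey}, which give isomorphic embeddings. Here the optimizer is unique, so it cannot distinguish between unit vectors, and the resulting embedding is isometric.

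\begin{Thm}\label{thm:weight}
Let $X\subset L_p$ be locally transitive. Suppose that either

\noindent(i) $p>2$ and $M:=\inf_{\mathcal C}\Psi>0$, or

\noindent(ii) $p<2$ and $M:=\sup_{\mathcal C}\Psi<\infty$.

\noindent Then there is a measurable function $w\ge0$ such that $\|x\|^s=\int|x|^sw$ for all $x\in X$. In particular, $X$ embeds isometrically in $L_s$.
\end{Thm}

\begin{proof}
In both cases $0<M<\infty$. Call a sequence $(a_n)$ in $\mathcal C$ \emph{optimizing} if $\Psi(a_n)\to M$. The proof has three steps.

\smallskip\noindent\emph{(1) There is a function $m\ge0$ such that $a_n^\theta\to m^\theta$ in $L_1$ for every optimizing sequence.}
For numbers $a,b\ge0$, let
\[
 D(a,b):=\Big|\frac{a^\theta+b^\theta}2-\Big(\frac{a+b}2\Big)^\theta\Big|.
\]
The expression inside the modulus is non--negative in case (i), where $\theta>1$, and non--positive in case (ii), where $\theta<1$. It vanishes only if $a=b$. Since $\mathcal C$ is convex, in either case
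\[
 \int D(a,b)\le\Big|\frac{\Psi(a)+\Psi(b)}2-M\Big|,\qquad a,b\in\mathcal C .
\]
By Lemma~\ref{lem:compare}, $|a^\theta-b^\theta|\le\eta(a^\theta+b^\theta)+C_\eta D(a,b)$ for each $\eta>0$. Thus $(a_n^\theta)$ is Cauchy in $L_1$ whenever $(a_n)$ is optimizing. Interlacing two such sequences shows that they have the same limit. Note that $\Psi(m)=M$.

\smallskip\noindent\emph{(2) For $t\ge0$, the number $\phi(t):=\Psi(m+t|x|^s)$ is the same for all unit vectors $x\in X$.}
Lemma~\ref{lem:compare} gives
\[
 |(a+b)^\theta-(m+b)^\theta|\le\eta(a^\theta+m^\theta+b^\theta)+C_\eta|a^\theta-m^\theta| .
\]
Therefore, for each fixed $b\ge0$ with $\Psi(b)<\infty$,
\begin{equation}\label{eq:cont}
 a_n^\theta\to m^\theta\ \mbox{ in } L_1\qquad\mbox{implies}\qquad\Psi(a_n+b)\to\Psi(m+b).
\end{equation}
Let $x,y$ be unit vectors. Take an optimizing sequence $a_n=\sum_i\lambda_{n,i}|x_{n,i}|^s$, written as convex combinations with unit vectors $x_{n,i}$. Choose a $(1/n)$--isometry $U_n$ from the span of $x$ and the $x_{n,i}$ into $X$ with $U_nx=y$, and put
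\[
 a_n':=\sum_i\lambda_{n,i}|U_nx_{n,i}|^s,\qquad\kappa_n:=\sum_i\lambda_{n,i}\|U_nx_{n,i}\|^s .
\]
Then $\kappa_n\to1$ and $a_n'/\kappa_n\in\mathcal C$. By Lemma~\ref{lem:stable}, the sequence $(a_n'/\kappa_n)$ is optimizing, so $(a_n')^\theta\to m^\theta$ in $L_1$. The same lemma gives
\[
 \Psi(a_n'+t|y|^s)\big/\Psi(a_n+t|x|^s)\to1 .
\]
The claim now follows from \eqref{eq:cont}.

\smallskip\noindent\emph{(3) Differentiation at $t=0$.}
As $t\downarrow0$, the quotient $((m+t|x|^s)^\theta-m^\theta)/t$ converges monotonically to $\theta m^{\theta-1}|x|^s$. In case (ii), this limit is read as $+\infty$ where $m=0$ and $x\ne0$, and as $0$ where $x=0$. Each quotient is integrable. By Step (2) and monotone convergence,
\[
 K:=\theta^{-1}\phi'(0+)=\int m^{\theta-1}|x|^s
\]
does not depend on the unit vector $x$.

In case (i), $|a_n-m|^\theta\le|a_n^\theta-m^\theta|$, so $a_n\to m$ in $L_\theta$. Hence $K=\int m^{\theta-1}a_n\to\int m^\theta$, and $K=M$.

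In case (ii), $K>0$ because $m^{\theta-1}>0$ almost everywhere. Since $(a_n+t|x|^s)/(1+t)\in\mathcal C$, Relation \eqref{eq:cont} gives $\phi(t)\le(1+t)^\theta M$. As $\phi(0)=M$, we obtain $K\le M$. In particular, every $x\in X$ vanishes almost everywhere on $\{m=0\}$.

In both cases, $w:=K^{-1}m^{\theta-1}\ind_{\{m>0\}}$ has the required property.
\end{proof}

Condition (ii) follows from type. This is known \cite{maurey,mp}. A short proof using max--stable random variables is given in the Appendix.

\begin{Lem}\label{lem:type}
If $X\subset L_p$ has type $q$ and $p<s<q\le2$, then $\sup_{\mathcal C}\Psi<\infty$.
\end{Lem}

The exponents that can occur below form the set
\[
 I_p:=[p,2)\ \mbox{ if } p<2,\qquad I_2:=\emptyset,\qquad I_p:=\{p\}\ \mbox{ if } p>2 .
\]

\begin{Thm}\label{thm:exponent}
Let $X\subset L_p$ be locally transitive and not a Hilbert space. Then $X$ is isometric to a null subspace of $L_r$ for some $r\in I_p$.
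\end{Thm}

\begin{proof}
Let $p>2$, and suppose that $\omega(u,v)\ge\kappa>0$ for all unit vectors $u,v\in X$. Fix a unit vector $v$. Since $|u|^2|v|^{p-2}\ge\min(|u|,|v|)^p$, H\"older's inequality gives
\[
 \Psi(a)^{2/p}\ge\int a|v|^{p-2}\ge\kappa,\qquad a\in\mathcal C .
\]
By Theorem~\ref{thm:weight}(i), $X$ is a Hilbert space, contrary to the assumption. So $X$ is null in $L_p$.

Let $p<2$ and put $r:=p_X\in[p,2]$. By Lemma~\ref{lem:type} and Theorem~\ref{thm:weight}(ii), $X$ embeds isometrically in $L_s$ for all $s\in(p,r)$. It therefore embeds isometrically in $L_r$, by (F3) if $r>p$ and trivially if $r=p$. Since $X$ is not a Hilbert space, $r<2$. In particular $X$ is infinite--dimensional. By (F2), applied to $X$ as a real space, there are unit vectors with $\|u_n\pm v_n\|^r\to2$. Lemma~\ref{lem:overlap} shows that the copy of $X$ in $L_r$ is null.
\end{proof}

\section{Divisible Subspaces}\label{sec:divisible}

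In this section the ambient space is $L_r$, and $\omega$ and $\Delta$ are computed with the exponent $r$.

\begin{Def}
A subspace $X\subset L_r$ is \emph{divisible} if for all $x\in X$ and $\delta>0$ there are $u,v\in X$ with
\[
 x=u+v,\qquad\omega(u,v)\le\delta\|x\|^r,\qquad\max(\|u\|^r,\|v\|^r)\le(\tfrac12+\delta)\|x\|^r .
\]
\end{Def}

Repeated division produces a dyadic tree in $X$. One cannot treat this tree as a small perturbation of a tree of disjoint functions. The overlap created by an early division never disappears, and it may be large compared with the vectors of a late generation. We shall represent the tree by a measure kernel, and remove the few branches that carry the overlap. Trees and kernels were used to detect copies of $L_r$ by Enflo and Starbird \cite{es}, Kalton \cite{kalton}, and Bourgain, Rosenthal and Schechtman \cite{brs}.

\begin{Thm}\label{thm:tree}
Let $X\subset L_r$ be divisible, let $x\in X$ be a unit vector and let $0<\eps<1$. Then there are operators $T:L_r\to X$ and $R:L_r\to L_r$ of norm at most one such that
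\[
 \|RT-I\|\le\eps\qquad\mbox{and}\qquad{\rm dist}(x,TL_r)\le\eps .
\]
In particular, $\|Tf\|\ge(1-\eps)\|f\|$ for all $f$, and $T(RT)^{-1}R$ is a projection of $L_r$ onto $TL_r$ of norm at most $(1-\eps)^{-1}$.
\end{Thm}

\begin{proof}
\emph{(1) The tree.} Let $\delta>0$. We write $\sigma,\tau$ for finite binary words, and $\tau\succeq\sigma$ if $\tau$ extends or equals $\sigma$. By divisibility, we can choose $x_\sigma\in X$ with
\[
 x_\emptyset=x,\qquad x_\sigma=x_{\sigma0}+x_{\sigma1},\qquad\|x_\sigma\|^r\le(3/4)^{|\sigma|},
\]
such that the functions $e_\sigma:=\min(|x_{\sigma0}|,|x_{\sigma1}|)$ satisfy $\sum_\sigma\|e_\sigma\|\le\delta$. Put $e:=\sum_\sigma e_\sigma$. Fix Borel representatives for which the identities above hold, and $e$ is finite, at every point. Define
\[
 V_\sigma:=\lim_{n\to\infty}\sum_{\tau\succeq\sigma,\ |\tau|=n}|x_\tau|,\qquad V:=V_\emptyset .
\]
The sums increase with $n$. Since $|a|+|b|\le|a+b|+2\min(|a|,|b|)$, we have
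\begin{equation}\label{eq:V}
 V_\sigma=V_{\sigma0}+V_{\sigma1},\qquad|x_\sigma|\le V_\sigma\le|x_\sigma|+2\sum_{\tau\succeq\sigma}e_\tau .
\end{equation}
Hence $1\le\|V\|\le1+2\delta$, and $\max_{|\sigma|=n}\|V_\sigma\|\to0$ as $n\to\infty$.

\smallskip\noindent\emph{(2) The kernel.} Let $S:=\{V>0\}\subset[0,1]$ and $\mathbb K:=\{0,1\}^{\mathbb N}$, and let $[\sigma]\subset\mathbb K$ denote the cylinder of $\sigma$. For $z\in S$, the formula $P_z[\sigma]:=V_\sigma(z)/V(z)$ defines a probability measure on $\mathbb K$, depending measurably on $z$. Consider the finite measure
\[
 Q(dz,dt):=V(z)^rP_z(dt)\,dz
\]
on $S\times\mathbb K$, and its marginal $\lambda$ on $\mathbb K$. Then $\lambda(\mathbb K)\ge1$ and
\[
 \lambda[\sigma]=\int_SV^{r-1}V_\sigma\le\|V\|^{r-1}\|V_\sigma\| ,
\]
so $\lambda$ has no atoms.

For $t\in[\sigma]$ with $|\sigma|=n$, put $h_n(z,t):=x_\sigma(z)/V_\sigma(z)$, where $0/0:=0$. Under the normalization of $Q$, the sequence $(h_n)$ is a martingale for the filtration generated by $z$ and the first $n$ digits of $t$. It is bounded by one. Its limit $h$ satisfies
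\begin{equation}\label{eq:h}
 V(z)\int_{[\sigma]}h(z,t)\,P_z(dt)=x_\sigma(z)\qquad\mbox{for almost all } z\in S.
\end{equation}
Moreover, $\int|h_n(z,t)|P_z(dt)=\sum_{|\sigma|=n}|x_\sigma(z)|/V(z)\to1$. Thus $|h|=1$, $Q$--almost everywhere.

Define $T_0:L_r(\lambda)\to L_r$ and $R_0:L_r\to L_r(\lambda)$ by
\[
 T_0f(z):=V(z)\int h(z,t)f(t)\,P_z(dt),\qquad
 R_0g:=\E_Q\big[\,\overline{h(z,t)}\,g(z)/V(z)\ \big|\ t\,\big],
\]
with $T_0f:=0$ off $S$. By Jensen's inequality, both have norm at most one. By \eqref{eq:h}, $T_0\ind_{[\sigma]}=x_\sigma$. The indicators of cylinders span a dense subspace of $L_r(\lambda)$, so $T_0$ takes its values in $X$.

\smallskip\noindent\emph{(3) The measures $P_z$ are close to point masses.} Fix $z\in S$. Let $\pi\in\mathbb K$ be the branch which, at each word $\sigma$, passes to a child $\sigma i$ with the larger value of $|x_{\sigma i}(z)|$. Let $\sigma_n$ be the initial segment of $\pi$ of length $n$, and let $\rho_n$ be the child of $\sigma_n$ that is not on $\pi$. Then $|x_{\rho_n}(z)|=e_{\sigma_n}(z)$. The cylinders $[\rho_n]$ partition $\mathbb K\setminus\{\pi\}$, and no word extends two different $\rho_n$. By \eqref{eq:V},
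\[
 V(z)\,P_z(\mathbb K\setminus\{\pi\})=\sum_nV_{\rho_n}(z)\le3e(z).
\]
It follows that $(P_z\otimes P_z)\{t\neq t'\}\le6e(z)/V(z)$. Therefore the measure
\[
 \lambda_1(B):=\int_SV(z)^r\,(P_z\otimes P_z)\{(t,t'):t\in B,\ t'\ne t\}\,dz
\]
on $\mathbb K$ satisfies $\lambda_1\le\lambda$ and
\[
 \lambda_1(\mathbb K)\le6\int_SV^{r-1}e\le6\delta(1+2\delta)^{r-1}=:\beta .
\]

\smallskip\noindent\emph{(4) Removing the overlap.} Since $|h|=1$, we have
\[
 R_0T_0f-f=\E_Q\big[\,\overline h\,(T_0f/V-hf)\ \big|\ t\,\big].
\]
Two applications of Jensen's inequality give
\begin{align*}
 \|R_0T_0f-f\|^r
 &\le\int_SV(z)^r\iint|h(z,t')f(t')-h(z,t)f(t)|^r\,P_z(dt')P_z(dt)\,dz\\
 &\le2^{r-1}\int_SV(z)^r\iint_{t\ne t'}\big(|f(t)|^r+|f(t')|^r\big)\,P_z(dt')P_z(dt)\,dz\\
 &=2^r\int|f|^r\,d\lambda_1 .
\end{align*}
Let $A:=\{d\lambda_1/d\lambda\le\sqrt\beta\}$. By Markov's inequality, $\lambda(\mathbb K\setminus A)\le\sqrt\beta$. Let $T$ be the restriction of $T_0$ to $L_r(A,\lambda)$, and let $Rg:=\ind_AR_0g$. As $T_0\ind=x$, we obtain
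\[
 \|RT-I\|\le2\beta^{1/(2r)},\qquad\|x-T\ind_A\|\le\beta^{1/(2r)} .
\]
Choose $\delta$ so small that $2\beta^{1/(2r)}\le\eps$. Then $(A,\lambda)$ is a standard non--atomic measure space of finite positive mass, so $L_r(A,\lambda)$ is isometric to $L_r$. This completes the proof.
\end{proof}

Divisibility is exactly what local transitivity means in the null case. The idea of moving a copy of $\ell_r^2$ to a prescribed vector also appears in \cite[Section 2]{dr}.

\begin{Prop}\label{prop:divisible}
Let $r\neq2$. A subspace $X\subset L_r$ is divisible if and only if it is null and locally transitive.
\end{Prop}

\begin{proof}
Let $X$ be null and locally transitive, and let $x\in X$ be a unit vector. Take unit vectors $u_n,v_n\in X$ with $\omega(u_n,v_n)\to0$. By Lemma~\ref{lem:overlap}, $\Delta(u_n,v_n)\to0$ and $c_n:=\|u_n+v_n\|\to2^{1/r}$. Choose $(1/n)$--isometries $U_n$ from the span of $u_n,v_n$ into $X$ with $U_n(u_n+v_n)=c_nx$. The vectors $u_n':=U_nu_n/c_n$ and $v_n':=U_nv_n/c_n$ satisfy
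\[
 u_n'+v_n'=x,\qquad\|u_n'\|^r,\ \|v_n'\|^r\to\tfrac12,\qquad\Delta(u_n',v_n')\to0 .
\]
By Lemma~\ref{lem:overlap} again, $\omega(u_n',v_n')\to0$. So $X$ is divisible.

Conversely, let $X$ be divisible. By Theorem~\ref{thm:tree}, it contains $\ell_r^2$ almost isometrically, so it is null by Lemma~\ref{lem:overlap}. Let $x,y\in X$ be unit vectors. Theorem~\ref{thm:tree}, applied to $y$, gives $T$ and $f\in L_r$ with $\|y-Tf\|\le\eps$. Then $\|f\|=1+O(\eps)$. Since $L_r$ is almost transitive, it has an isometry $g$ with $\|gx-f\|=O(\eps)$. The restriction of $Tg$ to $X$ is an $O(\eps)$--isometry into $X$, and it maps $x$ to within $O(\eps)$ of $y$.
\end{proof}

\section{Classification Results}\label{sec:class}

\subsection{Locally transitive subspaces}

We can now prove the main result.

\begin{Thm}\label{thm:main}
Let $X\subset L_p$ be almost transitive or, more generally, locally transitive. If $X$ is not a Hilbert space, then there is a unique exponent $r$ such that:

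\noindent(i) $X$ embeds isometrically in $L_r$;

\noindent(ii) for every $\eps>0$, $X$ contains an $\eps$--isometric copy of $L_r$ which is the range of a projection on $X$ of norm at most $1+\eps$.

\noindent This exponent belongs to $I_p$.
\end{Thm}

\begin{proof}
By Theorem~\ref{thm:exponent}, $X$ is isometric to a null subspace of $L_r$ with $r\in I_p$. This subspace is divisible by Proposition~\ref{prop:divisible}, and Theorem~\ref{thm:tree} gives (ii). If $r'$ also satisfies (i) and (ii), then $L_r$ and $L_{r'}$ embed in each other, and $r=r'$ by (F1).
\end{proof}

Local transitivity imposes no other restriction on the isomorphic type.

\begin{Thm}\label{thm:iff}
A non--zero Banach space $Y$ is isomorphic to a locally transitive subspace of $L_p$ if and only if one of the following holds:

\noindent(i) $Y$ is isomorphic to a separable Hilbert space;

\noindent(ii) for some $r\in I_p$, each of $Y$ and $L_r$ embeds isomorphically in the other.
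\end{Thm}

\begin{proof}
Necessity follows from Theorem~\ref{thm:main}, and the sufficiency of (i) from (F1). Assume (ii), and regard $Y$ as a subspace of $L_r$. By (F5), $Y$ contains a complemented copy of $L_r$. Since $L_r\simeq L_r\oplus L_r$, we have $Y\simeq Y\oplus L_r$.

On $L_r([0,1]^2)$, consider the projection $Pf(z):=\int_0^1f(z,t)\,dt$, and let
\[
 X:=\{f\in L_r([0,1]^2):Pf\in Y\}=Y\oplus\ker P .
\]
Let $\epsilon_k$ be the Rademacher functions of the variable $t$. The functions $g(z)\epsilon_1(t)$ form a complemented copy of $L_r$ in $\ker P$. Hence $\ker P\simeq L_r$ by (F4), and $X\simeq Y$.

We check that $X$ is divisible. Let $f\in X$. Approximating $f$ by functions that are dyadic step functions in $t$, we see that
\[
 \|P(f\epsilon_k)\|\to0\qquad\mbox{and}\qquad\|f\ind_{\{\epsilon_k=\pm1\}}\|^r\to\|f\|^r/2 .
\]
Put $d_k:=f\epsilon_k-P(f\epsilon_k)\in\ker P$. The two vectors $(f\pm d_k)/2$ belong to $X$ and have sum $f$. Their distances from the disjoint functions $f\ind_{\{\epsilon_k=\pm1\}}$ tend to zero. So $X$ is divisible, and it is locally transitive by Proposition~\ref{prop:divisible}. By (F1), it embeds isometrically in $L_p$.
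\end{proof}

\subsection{Complemented subspaces, the rotation problem and renormings}

\begin{Coro}\label{coro:compl}
Let $X\subset L_p$ be almost transitive and isomorphic to a complemented subspace of $L_p$. Then $X$ is a Hilbert space or is isomorphic to $L_p$.
\end{Coro}

\begin{proof}
If $X$ is not a Hilbert space, it contains a complemented copy of $L_r$ with $r\ne2$. By (F4), $r=p$ and $X\simeq L_p$.
\end{proof}

Both alternatives occur, so this determines the almost transitive complemented subspaces of $L_p$ up to isomorphism. The next statement is immediate from Theorem~\ref{thm:main}.

\begin{Coro}\label{coro:mazur}
Let $X\subset L_p$ be transitive, or only almost transitive. If $X$ contains no isomorphic copy of $L_r$ for any $r\in I_p$, then $X$ is isometric to a Hilbert space.
\end{Coro}

For $p>2$, this applies to every subspace that does not contain $L_p$. It covers all isomorphic copies in $L_p$ of $\ell_p(\ell_2)$, of the spaces $R_\alpha^p$, $\alpha<\omega_1$, of \cite{brs}, and of their subspaces.

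An averaging argument extends these results to some equivalent norms. Recall that a topological group is \emph{amenable} if each of its continuous affine actions on a non--empty compact convex set has a fixed point.

\begin{Coro}\label{coro:amenable}
Let $Y$ be isomorphic to a subspace of $L_p$. Suppose that a group $G$ of isometries of $Y$, amenable in the strong operator topology, has a dense orbit in the unit sphere. Then $Y$ embeds isometrically in $L_p$. Hence Theorem~\ref{thm:main} and Corollaries~\ref{coro:compl} and~\ref{coro:mazur} apply to $Y$.
\end{Coro}

\begin{proof}
Let $J:Y\to L_p$ be an isomorphic embedding. Let $\mathcal K$ be the closed convex hull of the functions $y\mapsto\|Jgy\|^p$, $g\in G$, in the topology of pointwise convergence. Its members lie between two fixed positive multiples of $\|\cdot\|^p$, and are uniformly Lipschitz on bounded sets. Thus $\mathcal K$ is compact, and the affine action $(g,F)\mapsto F\circ g^{-1}$ is continuous. A fixed point is continuous and constant on a dense subset of the sphere, so it equals $c\|\cdot\|^p$ for some $c>0$. Every finite convex combination of the generating functions has the form $\|Ty\|^p$, for an operator $T:Y\to L_p$ with $\|T\|\le\|J\|$. Now apply (F3).
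\end{proof}

\section{Nowhere Vanishing Examples and Open Questions}\label{sec:examples}

The space $L_p$, $p\ne2$, fails to be transitive because some of its elements have full support and others do not. The same classical argument applies to subspaces.

\begin{Prop}\label{prop:disjoint}
A transitive subspace $X\subset L_p$, $p\ne2$, contains no two non--zero vectors with disjoint supports.
\end{Prop}

\begin{proof}
Let $(x_n)$ be dense in the unit sphere of $X$, and let the $\gamma_n$ be independent and uniform on $[0,1]$. By Fubini's theorem, the support of $x_0:=\sum_n2^{-n}\gamma_nx_n$ almost surely contains that of every $x_n$, up to null sets. Fix such an $x_0$. No non--zero element of $X$ is disjoint from it. By Lemma~\ref{lem:overlap}, disjointness is equivalent to $\Delta=0$, so isometries preserve it. The result follows by transitivity.
\end{proof}

If Theorem~\ref{thm:main}(ii) held with $\eps=0$, then Proposition~\ref{prop:disjoint}, applied in $L_r$, would settle Mazur's problem for all subspaces of $L_p$. We show that it does not hold with $\eps=0$. Call a space of functions \emph{nowhere vanishing} if each of its non--zero elements is non--zero almost everywhere.

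\begin{Thm}\label{thm:example}
Let $p\neq2$, let $Y\subset L_p$ have dimension at least two, and let $\eps>0$. There is an almost transitive, null and nowhere vanishing subspace $X\subset L_p$ that contains a $1$--complemented $\eps$--isometric copy of $Y$. This space contains $L_p$ almost isometrically, but it does not contain $\ell_p^2$ isometrically.
\end{Thm}

The space $X$ will be an infinite tensor product. Bourgain and Rosenthal \cite{br} enlarged subspaces of $L_1$ by multiplying them with independent variables. Repeating each factor infinitely often to gain homogeneity is a familiar device for tensor products of von Neumann algebras (compare \cite{cs}). For $p=1$, nowhere vanishing spaces are smooth, and a related non--closed smooth subspace of $L_1$ was constructed by Hamad \cite{hamad}.

By a \emph{factor} we mean a nowhere vanishing subspace $E\subset L_p(\Omega,\mu)$ containing the constants, where $(\Omega,\mu)$ is a standard non--atomic probability space. For a finite or infinite sequence of factors $E_k\subset L_p(\Omega_k,\mu_k)$, let $\bigotimes_kE_k$ be the closed span in $L_p(\prod_k\mu_k)$ of the finite products $f_1(z_1)\cdots f_n(z_n)$ with $f_k\in E_k$.

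\begin{Lem}\label{lem:zeroone}
The space $\bigotimes_kE_k$ is a factor.
\end{Lem}

\begin{proof}
Let $f\in\bigotimes_kE_k$ and $N:=\{f=0\}$. Choose finite sums of products $f^{(n)}$ with $\sum_n\|f-f^{(n)}\|^p<\infty$, and fix $k$. By Fubini's theorem, for almost all values of the other coordinates, the sections of the $f^{(n)}$ in the variable $z_k$ converge in $L_p(\mu_k)$ to the section of $f$. That section therefore lies in $E_k$, and its zero set has measure $0$ or $1$. Hence $\ind_N$ is unchanged, almost everywhere, by averaging over $z_k$.

As this holds for every $k$, the function $\ind_N$ is unchanged by averaging over any finite set of coordinates. So $N$ has probability $0$ or $1$, by Kolmogorov's zero--one law if the product is infinite. Thus $f$ is either zero or non--zero almost everywhere.
\end{proof}

If $E\subset L_p(\mu)$ is nowhere vanishing and $u\in E$ is a unit vector, then
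\[
 E^u:=\{f/u:f\in E\}\subset L_p(|u|^p\mu)
\]
is a factor. The map $f\mapsto f/u$ is an isometry of $E$ onto $E^u$ that sends $u$ to $\ind$.

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Let $(\varphi_n)$ be norm--one functionals separating the points of $Y$. Let $(\gamma_n)$ be independent standard Gaussian variables on a second copy of $[0,1]$. For small $\delta>0$, the map
\[
 y\longmapsto y(z)+\delta\sum_n2^{-n}\varphi_n(y)\gamma_n(t)
\]
is an $\eps$--isometry of $Y$ into $L_p([0,1]^2)$. For $y\ne0$, the second term is independent of the first and its law has no atoms. So the range is nowhere vanishing. Dividing by one of its unit vectors, we obtain a factor $E_*$ that is $\eps$--isometric to $Y$.

Starting from $E_*$, we build a countable family $\mathcal F$ of factors in stages. At each stage, and for each finite sequence $F_1,\dots,F_n$ of factors already present, fix a countable dense subset $\mathcal D(F)$ of the unit sphere of $F:=F_1\otimes\dots\otimes F_n$. Then add the factors $F^u$, $u\in\mathcal D(F)$. This is possible by Lemma~\ref{lem:zeroone}. Let $\mathcal F$ be the union of all the stages.

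Let $(E_k)_{k\ge1}$ list each member of $\mathcal F$ infinitely often, with $E_1=E_*$, and put
\[
 X:=\bigotimes_{k\ge1}E_k,\qquad X_n:=E_1\otimes\dots\otimes E_n\subset X .
\]
The product measure space is isomorphic to $[0,1]$, so we may regard $X$ as a subspace of $L_p$. It is nowhere vanishing by Lemma~\ref{lem:zeroone}. The conditional expectation with respect to the first coordinate projects $X$ onto $E_*$.

Let $u\in\mathcal D(X_n)$. Division by $u$, together with the corresponding change of measure on the first $n$ coordinates, is an isometry of $X$ onto
\[
 X_n^u\otimes E_{n+1}\otimes E_{n+2}\otimes\cdots
\]
which sends $u$ to $\ind$. The sequence $X_n^u,E_{n+1},E_{n+2},\dots$ again lists each member of $\mathcal F$ infinitely often, so it is a rearrangement of $(E_k)$. A permutation of the coordinates therefore maps the last space isometrically onto $X$ and fixes $\ind$. Thus the orbit of $\ind$ contains the dense set $\bigcup_n\mathcal D(X_n)$, and $X$ is almost transitive.

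Finally, $E_*$ contains a non--constant function $f$. If $c$ is in the essential range of $f$, then $v:=(f-c)/\|f-c\|$ has non--constant modulus, so $\rho:=\int|v|^{p/2}<1$. The product $v_n$ of $n$ copies of $v$, placed in $n$ coordinates that carry $E_*$, is a unit vector of $X$. We have
\[
 \omega(\ind,v_n)\le\int|v_n|^{p/2}=\rho^n\to0 ,
\]
so $X$ is null. By Proposition~\ref{prop:divisible} and Theorem~\ref{thm:tree}, it contains $L_p$ almost isometrically. The basis vectors of an isometric copy of $\ell_p^2$ would be disjoint by Lemma~\ref{lem:overlap}, which is impossible in $X$.
\end{proof}

By the results above, a counterexample to Mazur's problem inside $L_p$ would be isometric to a divisible subspace of some $L_r$, $r\ne2$, with no disjoint pair of non--zero vectors. Theorem~\ref{thm:example} shows that these two properties are compatible with almost transitivity. We do not claim that any of its spaces is transitive.

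\begin{Question}
Can a divisible subspace of $L_r$, $r\ne2$, be transitive?
\end{Question}

A negative answer is equivalent to a positive solution of Mazur's problem for all subspaces of the spaces $L_p$. For equivalent norms, our method stops at Corollary~\ref{coro:amenable}.

\begin{Question}
Let $Y$ be almost transitive and isomorphic to a complemented subspace of $L_p$. Must $Y$ be isomorphic to $L_p$ or to a Hilbert space, with no amenability assumption?
\end{Question}

\appendix
\section{Proofs of Auxiliary Results}

\begin{proof}[Proof of Lemma~\ref{lem:compare}]
By homogeneity, it suffices to work on the compact set $\{N=1\}$. On its compact subset $\{F\ge\eta\}$, the function $G$ does not vanish, so $F/G$ is bounded there by some $C_\eta$. On the rest of the set, $F\le\eta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:overlap}]
For scalars $a,b$, let $d(a,b):=|a+b|^p+|a-b|^p-2|a|^p-2|b|^p$. If $p<2$, concavity and the parallelogram law give
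\[
 |a+b|^p+|a-b|^p\le2(|a|^2+|b|^2)^{p/2}\le2(|a|^p+|b|^p),
\]
and the last inequality is strict unless $ab=0$. If $p>2$, both inequalities are reversed. So $d$ has constant sign, and it vanishes exactly where $\min(|a|,|b|)^p$ does. In particular, $|\Delta(u,v)|=\int|d(u,v)|$.

Apply Lemma~\ref{lem:compare} to $|d|$ and $\min(|a|,|b|)^p$, in both orders, with $N=|a|^p+|b|^p$. Integrating, and letting $n\to\infty$ and then $\eta\to0$, gives the equivalence. The last assertion follows in the same way, with $F=\big||a+b|^p-|a|^p-|b|^p\big|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:type}]
For scalars $c_i$, Jensen's inequality gives $\max_i|c_i|^p\le\E|\sum_i\epsilon_ic_i|^p$. Since $p\le2$ and $X$ has type $q$,
\begin{equation}\label{eq:max}
 \int\max_i|y_i|^p\le\tau^p\Big(\sum_i\|y_i\|^q\Big)^{p/q},\qquad y_i\in X .
\end{equation}
Let $Z_i$ be independent Fr\'echet variables, with $\PP(Z_i\le t)=\exp(-t^{-s})$ for $t>0$. For $c_i\ge0$, the variable $\max_ic_iZ_i$ has the law of $(\sum_ic_i^s)^{1/s}Z_1$. Also, $0<\E Z_1^p<\infty$ because $p<s$.

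Let $a=\sum_i\lambda_i|x_i|^s$ be a convex combination with unit vectors $x_i\in X$. Put $Y_i:=\lambda_i^{1/s}Z_i$ and $W:=(\sum_iY_i^q)^{1/q}$. By Fubini's theorem and \eqref{eq:max},
\[
 \Psi(a)\,\E Z_1^p=\E\int\max_i|Y_ix_i|^p\le\tau^p\,\E W^p .
\]
Since $\PP(Y_i>u)\le\lambda_iu^{-s}$, we have $\E\min(Y_i,t)^q\le\lambda_i\,q\,t^{q-s}/(q-s)$. If $W>t$, then $\sum_i\min(Y_i,t)^q\ge t^q$. Markov's inequality yields
\[
 \PP(W>t)\le\frac q{q-s}\,t^{-s},\qquad t>0 .
\]
As $p<s$, the moment $\E W^p$ is bounded by a constant depending only on $p$, $q$ and $s$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ak} F.~Albiac and N.~J. Kalton. {\em Topics in Banach Space Theory}. Springer, New York, 2006.

\bibitem{banach} S.~Banach. {\em Th\'eorie des op\'erations lin\'eaires}. Warsaw, 1932.

\bibitem{becerra} J.~Becerra Guerrero and A.~Rodr\'{\i}guez-Palacios. Transitivity of the norm on Banach spaces. {\em Extracta Math.}, 17:1--58, 2002.

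\bibitem{br} J.~Bourgain and H.~P. Rosenthal. Martingales valued in certain subspaces of $L^1$. {\em Israel J. Math.}, 37:54--75, 1980.

\bibitem{brs} J.~Bourgain, H.~P. Rosenthal, and G.~Schechtman. An ordinal $L^p$-index for Banach spaces, with application to complemented subspaces of $L^p$. {\em Ann. of Math.}, 114:193--228, 1981.

\bibitem{cfr} F.~Cabello S\'anchez, V.~Ferenczi, and B.~Randrianantoanina. On Mazur rotations problem and its multidimensional versions. {\em S\~ao Paulo J. Math. Sci.}, 16:406--458, 2022.

\bibitem{cs} A.~Connes and E.~St\o rmer. Homogeneity of the state space of factors of type III$_1$. {\em J. Funct. Anal.}, 28:187--196, 1978.

\bibitem{dk} D.~Dacunha-Castelle and J.-L. Krivine. Applications des ultraproduits \`a l'\'etude des espaces et des alg\`ebres de Banach. {\em Studia Math.}, 41:315--334, 1972.

\bibitem{dr} S.~J. Dilworth and B.~Randrianantoanina. On an isomorphic Banach--Mazur rotation problem and maximal norms in Banach spaces. {\em J. Funct. Anal.}, 268:1587--1611, 2015.

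\bibitem{es} P.~Enflo and T.~W. Starbird. Subspaces of $L^1$ containing $L^1$. {\em Studia Math.}, 65:203--225, 1979.

\bibitem{fr} V.~Ferenczi and C.~Rosendal. On isometry groups and maximal symmetry. {\em Duke Math. J.}, 162:1771--1831, 2013.

\bibitem{gjk} P.~Greim, J.~E. Jamison, and A.~Kami\'nska. Almost transitivity of some function spaces. {\em Math. Proc. Cambridge Philos. Soc.}, 116:475--488, 1994.

\bibitem{hamad} S.~Hamad. About smooth and non-poor subspaces of Daugavet spaces. arXiv:2604.24529.

\bibitem{hardin} C.~D. Hardin, Jr. Isometries on subspaces of $L^p$. {\em Indiana Univ. Math. J.}, 30:449--465, 1981.

\bibitem{jmst} W.~B. Johnson, B.~Maurey, G.~Schechtman, and L.~Tzafriri. Symmetric structures in Banach spaces. {\em Mem. Amer. Math. Soc.}, 19(217), 1979.

\bibitem{kalton} N.~J. Kalton. The endomorphisms of $L_p$ $(0\le p\le1)$. {\em Indiana Univ. Math. J.}, 27:353--381, 1978.

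\bibitem{lusky} W.~Lusky. A note on rotations in separable Banach spaces. {\em Studia Math.}, 65:239--242, 1979.

\bibitem{maurey} B.~Maurey. Th\'eor\`emes de factorisation pour les op\'erateurs lin\'eaires \`a valeurs dans les espaces $L^p$. {\em Ast\'erisque}, 11, 1974.

\bibitem{mp} B.~Maurey and G.~Pisier. S\'eries de variables al\'eatoires vectorielles ind\'ependantes et propri\'et\'es g\'eom\'etriques des espaces de Banach. {\em Studia Math.}, 58:45--90, 1976.

\bibitem{rolewicz} S.~Rolewicz. {\em Metric Linear Spaces}. Second edition, Reidel, Dordrecht, 1985.

\bibitem{rosenthal} H.~P. Rosenthal. On subspaces of $L^p$. {\em Ann. of Math.}, 97:344--373, 1973.

\bibitem{samorodnitsky} G.~Samorodnitsky. Null flows, positive flows and the structure of stationary symmetric stable processes. {\em Ann. Probab.}, 33:1782--1803, 2005.

\bibitem{talponen} J.~Talponen. On asymptotic transitivity in Banach spaces. arXiv:math/0610547.

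\bibitem{wu} J.~Wu. Finite-codimensional geometry and nonlinear rigidity in Banach spaces. arXiv:2612.43981.

\end{thebibliography}
\end{document}
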